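\documentclass[11pt]{amsart}
\usepackage[margin=3.15cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\Stein}{Stein}
\DeclareMathOperator{\Liou}{Liou}
\DeclareMathOperator{\Min}{Min}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Fillings of torus bundles up to Stein deformation]
{Fillings of contact torus bundles up to Stein deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Golla and Lisca put a contact structure $\xi_Y$ on each member $Y$ of a large family $\F$ of torus bundles, and showed that it has finitely many Stein fillings up to diffeomorphism. Finiteness has since been established up to symplectic deformation. We classify the fillings up to deformation through Stein structures. We show that (i) every Stein filling of $(Y,\xi_Y)$ deforms to an affine log Calabi--Yau surface, (ii) the deformation class of a filling $P$ is determined by the oriented homotopy type of $(P,\del P)$ and (iii) there is one class when $Y$ is elliptic or parabolic, and there are finitely many when $Y$ is hyperbolic. The main step is an existence theorem for plurisubharmonic functions on almost complex 4--manifolds, which also works in families.
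\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Two Stein domains are \textbf{Stein deformation equivalent} if, once they are identified by a suitable diffeomorphism, their complex structures are joined by a smooth path of Stein structures. Fillings have been classified up to this relation by Eliashberg and Cieliebak~\cite{El,CE} for the 3--sphere, by Hind~\cite{Hi} for the standard lens spaces $L(p,1)$, and by Lisi, Van Horn-Morris and Wendl~\cite{LVW} for manifolds with a Lefschetz-amenable planar spinal open book.

Golla and Lisca~\cite{GL} introduced a family $\F$ of torus bundles over the circle, each with a Stein fillable contact structure $\xi_Y$. They proved that the Stein fillings of $(Y,\xi_Y)$ have $c_1=0$ and $b_1=0$, and that they form finitely many diffeomorphism classes, only one if $Y$ is elliptic. Li, Mak and Min~\cite[Theorem~1.6]{LMM} showed that the minimal strong fillings form finitely many symplectic deformation classes, each containing a Stein filling. Min, Roy and Wang~\cite{MRW1} obtained uniqueness up to symplectic deformation for the parabolic bundles and for three of the elliptic ones. A symplectic deformation need not pass through Stein structures, or even through exact forms. Whether it can always be replaced by a Stein deformation is Question~1 of~\cite{LVW}. Here we show that for these fillings it can, and we classify them up to Stein deformation.

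A \textbf{Looijenga pair} $(X,D)$ will be a smooth projective rational surface with an anticanonical cycle $D=C_1\cup\dots\cup C_\ell$ of smooth rational curves. We call the pair \textbf{affine} if some combination $\sum z_iC_i$ with all $z_i>0$ is ample. Cutting off the end of the affine surface $X\setminus D$ then gives a Stein domain $P(X,D)$. Our main result reads as follows.

\begin{thm}\label{t:main}
Let $Y\in\F$.
\begin{enumerate}
\item Every Stein filling of $(Y,\xi_Y)$ is Stein deformation equivalent to $P(X,D)$ for some affine Looijenga pair $(X,D)$.
\item Two Stein fillings $P$, $P'$ of $(Y,\xi_Y)$ are Stein deformation equivalent if and only if there is an orientation-preserving homotopy equivalence $(P,\del P)\to(P',\del P')$.
\item Up to Stein deformation equivalence, $(Y,\xi_Y)$ has exactly one Stein filling if $Y$ is elliptic or parabolic, and finitely many if $Y$ is hyperbolic.
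\end{enumerate}
\end{thm}

Uniqueness fails for infinitely many hyperbolic bundles by~\cite[Proposition~3.6]{GL}. Outside the parabolic case, no assumption on the contact structure of the second filling is needed.

\begin{cor}\label{c:rigid}
Let $Y\in\F$ be elliptic or hyperbolic and let $P$ be a Stein filling of $(Y,\xi_Y)$. Then every Stein domain orientation-preserving homeomorphic to $P$ is Stein deformation equivalent to $P$.
\end{cor}

Let us recall $\F$ in the form provided by~\cite[Theorem~2.5]{GL}. A \textbf{cap} of a contact 3--manifold is a compact symplectic 4--manifold having it as strongly concave boundary. Each $(Y,\xi_Y)$ is defined by a cap $W_Y$, which is the concave neighborhood constructed by Li and Mak~\cite{LM1} of a cycle $D$ of symplectic spheres meeting transversely and positively. The possible sequences of self-intersections are:
\begin{enumerate}
\item[(a)] $(1,0,\ep-1)$ and $(-1,\ep-2)$ with $\ep\in\{-1,0,1\}$, giving the elliptic bundles;
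\item[(b)] $(0,n)$ with $n\le4$, giving parabolic bundles;
\item[(c)] $(1,2-c)$ with $c\ge3$, and $(1,1-c_1,-c_2,\dots,-c_{m-1},1-c_m)$, giving hyperbolic bundles.
\end{enumerate}
In (c) the $c_i$ are at least $2$ and not all equal to $2$, and $(c_1,\dots,c_m)$ dominates termwise a sequence obtained from $(0,0)$ by moves $(\dots,a,b,\dots)\mapsto(\dots,a+1,1,b+1,\dots)$. In all cases the monodromy has trace less than $2$.

Theorem~\ref{t:main} rests on a statement that is not special to torus bundles. Write $\Stein(Y,\xi)$, $\Liou(Y,\xi)$ and $\Min(Y,\xi)$ for the sets of Stein, Liouville and minimal strong fillings of $(Y,\xi)$. They are taken up to diffeomorphism and, respectively, Stein homotopy, Liouville homotopy and symplectic homotopy with convex boundary. On an almost complex manifold put $\la_\phi=-d\phi\circ J$, and call $\phi$ \textbf{$J$--convex} if $d\la_\phi$ tames $J$. Following~\cite{LVW}, an \textbf{almost Stein structure} on a compact manifold $P$ is a pair $(J,\phi)$, where $J$ need not be integrable and $\phi\le 0$ is $J$--convex with $\del P$ as regular zero level. Finally, a \textbf{free sphere} in a symplectic 4--manifold is an immersed sphere in its interior which has $c_1=2$ and is holomorphic for some tame almost complex structure.

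\begin{thm}\label{t:general}
Suppose that the closed contact 3--manifold $(Y,\xi)$ has a cap containing a free sphere.
\begin{enumerate}
\item The natural maps $\Stein(Y,\xi)\to\Liou(Y,\xi)\to\Min(Y,\xi)$ are bijections.
\item For a compact 4--manifold $P$, let $\mathcal S$ and $\mathcal L$ be the spaces of almost Stein structures and of Liouville forms on $P$ whose boundary is contactomorphic to $(Y,\xi)$. Then $(J,\phi)\mapsto\la_\phi$ is a weak homotopy equivalence $\mathcal S\to\mathcal L$.
\end{enumerate}
The hypothesis holds for $(Y,\xi_Y)$ whenever $Y\in\F$.
\end{thm}

For $Y\in\F$ the surjectivity of the composition in (1) is contained in~\cite{LMM}; see also the construction of Stein structures on nearly Lefschetz fibrations announced in~\cite{MRW2}. What Theorem~\ref{t:main} needs is injectivity. The closest earlier result is the quasiflexibility theorem of~\cite{LVW}, which gives injectivity for Stein domains with a Lefschetz fibration of fiber genus zero. It covers none of the fillings in Theorem~\ref{t:main}. Indeed, $b_1(P)=0$ would force the base to be a disc, so $P$ would be negative definite~\cite{Et}, whereas $b_1(Y)=1$ and $b_1(P)=0$ make its intersection form degenerate.

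We do not treat virtually overtwisted torus bundles (see~\cite{Ch}), nor the links of simple elliptic and cusp singularities. Cusp links have infinitely many strong fillings by Kasuya and Oba~\cite{KO}.

Section~\ref{s:psh} constructs $J$--convex functions by sweeping a closed manifold with free spheres. Section~\ref{s:homotopies} deduces Theorem~\ref{t:general}. In Section~\ref{s:fillings} we combine it with the classification of symplectic Looijenga pairs by Li and Mak to compare fillings with affine surfaces. Theorem~\ref{t:main} and Corollary~\ref{c:rigid} are proved in Section~\ref{s:identify}. Manifolds are assumed connected and holomorphic spheres nonconstant.

\section{Construction of plurisubharmonic functions}\label{s:psh}

The goal of this section is Theorem~\ref{t:psh}, which produces $J$--convex functions on domains disjoint from a free sphere. For a function $\phi$ on an almost complex 4--manifold, set
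\[
L_\phi(v)=d\la_\phi(v,Jv),\qquad \del\phi=d\phi+i\la_\phi .
\]
Thus $L_\phi$ is a Hermitian quadratic form and $\del\phi$ is complex linear. For a function $\chi$ of one variable and a $J$--holomorphic map $u(s+it)$, direct computation gives
\begin{equation}\label{e:levi}
L_{\chi\circ\phi}(v)=\chi'(\phi)L_\phi(v)+\chi''(\phi)|\del\phi(v)|^2,
\qquad L_\phi(\del_su)=(\del_s^2+\del_t^2)(\phi\circ u).
\end{equation}
In particular, if $L_\phi$ is positive on $\ker\del\phi$ along a compact set, then $e^{m\phi}$ is $J$--convex near that set for large $m$.

\subsection*{Local maximum sets}
A closed set $K$ is a \textbf{local maximum set} if there is no point $p\in K$ and no function $\phi$, $J$--convex near $p$, such that $\phi|_K$ has a local maximum at $p$. This is a local property, and it depends only on the 1--jet of $J$ at the points of $K$. For integrable $J$ the notion goes back to S\l odkowski~\cite{Sl}. In that case the first lemma below is a known application of Sullivan's duality argument~\cite{Su} (see Sibony~\cite{Sib}), and the second is a form of Hartogs' continuity principle.

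\begin{lemma}\label{l:duality}
Let $P$ be a compact subset of an almost complex 4--manifold $(X,J)$. If no function is $J$--convex near $P$, then $P$ contains a nonempty local maximum set.
\end{lemma}

\begin{proof}
Fix a metric, and let $\Omega$ be the compact space of unit tangent vectors at points of $P$. The functions $L_\phi|_\Omega$, $\phi\in C^\infty(X)$, form a linear subspace of $C^0(\Omega)$ which misses the open cone of positive functions. By the theorems of Hahn--Banach and Riesz, there is a nonzero positive measure $\mu$ on $\Omega$ with $\int L_\phi\,d\mu=0$ for all $\phi$. Let $K\subset P$ be the projection of its support.

Suppose that $\phi$ is $J$--convex near $p\in K$ and that $\phi|_K$ has the local maximum $\phi(p)=0$. Subtract a small multiple of the squared distance from $p$. We may then assume that $\phi$ is $J$--convex near a closed ball $V$ centered at $p$, and that $\phi\le-2\delta<0$ on $K\cap\del V$. Choose a smooth convex function $\chi$ which vanishes on $(-\infty,-\delta]$ and has $\chi'>0$ elsewhere. The function equal to $\chi\circ\phi$ on $V$ and to zero outside $V$ is smooth near $K$, so it agrees near $K$ with some $\psi\in C^\infty(X)$. By~\eqref{e:levi}, $L_\psi$ is nonnegative over $K$ and positive near $p$. Hence $\int L_\psi\,d\mu>0$, a contradiction.
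\end{proof}

\begin{lemma}\label{l:hartogs}
Let $\Delta\subset\C$ be a closed disc and $B\subset\C$ an open disc. Let $J$ be an almost complex structure on $\Delta\times B$ for which each map $z\mapsto(z,w)$ is holomorphic, and let $K\subset\Delta\times B$ be a local maximum set disjoint from $\del\Delta\times B$. Then the projection of $K$ to $B$ is either empty or all of $B$.
\end{lemma}

\begin{proof}
Assume otherwise. The projection is closed, so some point $c\in B$ outside it has a unique nearest point $w_0$ in it. Let $V\subset B\setminus\{c\}$ be a closed disc centered at $w_0$, and put $Q=\Delta\times V$ and $r(z,w)=-|w-c|^2$. Write $z=s+it$. Since $r$ is constant on the holomorphic discs, $\del r(\del_s)=0$ and $L_r(\del_s)=0$. Since $dr\ne0$ on $Q$, there is a vector field $\nu$ on $Q$ with $\del r(\nu)=1$. Choose $M$ such that, on $Q$,
\[
|L_r(\del_s+\zeta\nu)|\le M|\zeta|\qquad\text{for all }\zeta\in\C\text{ with }|\zeta|\le1 .
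\]
Fix $k>2M$, and set $\psi=e^{ks}$ and $\phi=r+\delta\psi$ with $\delta>0$ small. The complex line $\ker\del\phi$ is spanned by
\[
v=\del_s+\zeta\nu,\qquad \zeta=-\frac{\delta k\psi}{1+\delta\,\del\psi(\nu)},
\]
and $|\zeta|\le2\delta k\psi\le1$ for small $\delta$. As $L_\psi(\del_s)=k^2\psi$, we find that, uniformly on $Q$,
\[
L_\phi(v)\ge\delta k(k-2M)\psi-O(\delta^2)>0 .
\]
Therefore $e^{m\phi}$ is $J$--convex on $Q$ for large $m$. The maximum of $r$ on $K\cap Q$ is attained only over $w_0$, and $K$ misses $\del\Delta\times V$. So for small $\delta$ the maximum of $e^{m\phi}$ on $K\cap Q$ is attained in the interior of $Q$. This contradicts the assumption on $K$.
\end{proof}

\subsection*{Sweeping by free spheres}
We need two standard facts about a tame almost complex structure $J$ on a closed symplectic 4--manifold $X$.
\begin{enumerate}
\item[(A)] An immersed $J$--sphere $u$ with $c_1=2$ is Fredholm regular. Up to reparametrization, the nearby $J$--spheres are the members $F(\cdot,w)$ of a smooth family $F\colon S^2\times B\to X$, where $B$ is a disc, $F(\cdot,0)=u$ and $F$ is a local diffeomorphism~\cite{Gr,HLS}. The reason is that the normal bundle has degree zero, so that nontrivial normal variations vanish nowhere.
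\item[(B)] Let $O\subset X$ be open and let $\gamma$ be a smooth path. Let $J'$ be generic among the tame structures equal to $J$ outside $O$. Then the simple $J'$--spheres which meet $O$ and have $c_1=k$ form a manifold of dimension $2k-2$. Those which meet $\gamma$ have expected dimension $2k-3$, and those which meet $\gamma$ and are not immersed have expected dimension at most $2k-5$. Each of these spaces is empty when the number is negative. See~\cite[Chapter~3]{MS} and, for critical points,~\cite{OZ} and~\cite[Appendix~A]{We2}.
\end{enumerate}
In (B) the marked points carrying the constraints need not be mapped to $O$. Indeed, the linearized equation can be solved, with prescribed holomorphic jets at the marked points, outside a small disc of injective points mapped to $O$. The error made by cutting off the solution there is absorbed by a variation of $J'$.

The next proof follows McDuff's way of moving a sphere through a prescribed point~\cite{Mc1,Mc2}. A local maximum set takes the role that a second convex boundary component has in~\cite{Mc1}.

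\begin{thm}\label{t:psh}
Let $J$ be a tame almost complex structure on a closed symplectic 4--manifold $X$, and let $P\subset X$ be a compact submanifold of codimension zero. Suppose that $P$ contains no $J$--sphere, and that $X\setminus P$ contains an immersed $J$--sphere $S$ with $c_1=2$. Then some function is $J$--convex near $P$.
\end{thm}

\begin{proof}
If not, Lemma~\ref{l:duality} gives a nonempty local maximum set $K\subset P$. Choose a smooth path $\gamma\colon[0,1]\to X$ from a point of $S$ to a point of $K$. Take $J'$ as in (B), with $O=X\setminus P$, very close to $J$. Since $J'=J$ on $P$, the set $K$ is a local maximum set for $J'$, and every $J'$--sphere meets $O$. By (A) and the implicit function theorem, there is a $J'$--sphere $u_0$ close to $S$ which passes through $\gamma(0)$ and misses $P$.

By (B), every simple $J'$--sphere has $c_1\ge1$. If it meets $\gamma$ it has $c_1\ge2$, and in the case of equality it is immersed. Hence a stable genus zero curve in the class $[S]$ which meets $\gamma$ has only one nonconstant component, and that component is simple and immersed.

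Let $\mathcal M$ be the space of pairs $(t,u)$, where $u$ is an unparametrized $J'$--sphere in the class $[S]$ with one marked point mapped to $\gamma(t)$. A stable curve with one marked point and one nonconstant component has no constant components. So $\mathcal M$ is compact by Gromov's theorem. By (A), the projection $\mathcal M\to[0,1]$ is a local homeomorphism, and therefore a covering. Lifting $[0,1]$, we obtain a continuous family of immersed $J'$--spheres $u_t$ through $\gamma(t)$, starting at $u_0$.

The sphere $u_0$ misses $K$ and $u_1$ meets it. Let $\tau>0$ be the first time at which $u_\tau$ meets $K$, and let $F\colon S^2\times B\to X$ be the family given by (A) around $u_\tau$. Since $u_\tau$ is not contained in $P$, after shrinking $B$ there is a small closed round disc $\Delta'\subset S^2$ with $F(\Delta'\times B)\cap P=\emptyset$. Let $\Delta$ be the closure of $S^2\setminus\Delta'$. Then $F^{-1}(K)\subset\Delta\times B$ is a local maximum set for $F^*J'$, disjoint from $\del\Delta\times B$. Its projection to $B$ contains $0$. It does not contain the parameters of the spheres $u_t$ with $t<\tau$ close to $\tau$. This contradicts Lemma~\ref{l:hartogs}.
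\end{proof}

The perturbation was supported outside $P$, so the theorem holds for the given $J$ with no genericity assumption. This is what allows us to use it in families.

\section{Stein homotopies}\label{s:homotopies}

We now prove Theorem~\ref{t:general}, starting with its last assertion.

\begin{lemma}\label{l:free}
For each $Y\in\F$, the contact manifold $(Y,\xi_Y)$ has a cap containing a free sphere.
\end{lemma}

\begin{proof}
A symplectic sphere whose only singularities are positive transverse double points is holomorphic for some tame $J$. If it has $c_1\ge2$, it becomes free after blowing up $c_1-2$ of its smooth points. This settles all cases in which $D$ has a component of square $0$ or $1$, and leaves the cycles $(-1,\ep-2)$.

As in the proof of~\cite[Theorem~3.2]{GL}, blowing down the first component of such a cycle gives a cap containing a symplectic sphere $C$ with one positive node and $c_1=2+\ep$. We are done unless $\ep=-1$. In that case choose a tame $J$ making $C$ holomorphic, and pass to the infinite cyclic cover of a regular neighborhood of $C$. The preimage of $C$ is a chain of embedded holomorphic spheres of square $-1$. Two adjacent ones are regular and meet transversely once, so the gluing theorem~\cite{Sik} gives holomorphic spheres close to their union, in the sum of their classes. This class is primitive, with square $0$ and $c_1=2$, so these spheres are embedded by adjunction. The projection of any of them to the cap is a free sphere.
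\end{proof}

An almost complex structure on a strong filling $(P,\om)$ of $(Y,\xi)$ is \textbf{adapted} if it is tame and preserves $\xi$. Adapted structures are the sections of a bundle with contractible fibers, subject to a contractible boundary condition. Hence they can be chosen in families, relative to any choice made over the boundary of the parameter space.

\begin{prop}\label{p:adapted}
Suppose that $(Y,\xi)$ has a cap $W$ containing a free sphere $S$, and let $J$ be an adapted structure on a strong filling $(P,\om)$.
\begin{enumerate}
\item If $P$ contains no $J$--sphere, then $(J,\phi)$ is almost Stein for some $\phi$.
\item A simple $J$--sphere in $P$ with $c_1\ge1$ is embedded and has square $-1$.
\end{enumerate}
\end{prop}

\begin{proof}
Rescale $W$ and glue it to $P$ along a piece of the symplectization of $Y$. This gives a closed symplectic manifold $X$. Extend $J$ to a tame structure on $X$ making $S$ holomorphic.

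(1) By Theorem~\ref{t:psh} there is a $J$--convex function $\psi$ on $P$, which we must adjust along the boundary. Let $h_0\le0$ be a defining function for $\del P$. Since $J$ is adapted, $\la_{h_0}$ restricts on $\del P$ to a positive multiple of the contact form. So $L_{h_0}$ is positive on $\xi=\ker\del h_0$. For large $m$, the function $h=e^{mh_0}-1$ is therefore $J$--convex on a collar $\{h\ge-3a\}$.

Let $\chi$ be convex, vanishing on $(-\infty,-2a]$ and with $\chi'>0$ elsewhere. Let $\beta$ be a function equal to $1$ on $\{h\le-a\}$ and to $0$ near $\del P$. By~\eqref{e:levi}, $L_{\chi\circ h}$ is nonnegative on $P$ and positive on $\{h\ge-a\}$. Hence
\[
\phi=\chi\circ h-\chi(0)+\delta\beta\psi
\]
is $J$--convex for small $\delta>0$, and has $\del P$ as a regular zero level. It is negative inside, because a $J$--convex function has no interior maximum.

(2) The free sphere forces $X$ to be a blowup of a rational or ruled surface (\cite{Mc2}, \cite[Chapter~7]{We1}), so $b_2^+(X)=1$. Extend the Liouville form near $\del W$ to a 1--form $\la$ on $W$. As in~\cite{LMY}, the form $\om-d\la$ extends by zero to a closed form $\sigma$ on $X$, and Stokes' theorem gives
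\[
\int_X\sigma^2=\int_W\om^2+\int_Y\la\wedge d\la>0 .
\]
The real homology class of a $J$--sphere $C\subset P$ is nonzero and orthogonal to $[\sigma]$, so $C\cdot C<0$. If $C$ is simple then $C\cdot C\ge c_1(C)-2$, with equality only when $C$ is embedded. The claim follows.
\end{proof}

If $(J,\phi)$ is almost Stein and $Z$ is the Liouville field of $\la_\phi$, then $d\phi(Z)=d\la_\phi(Z,JZ)$. So $Z$ is gradient-like for $\phi$. After a generic perturbation of the functions, almost Stein structures and paths of them thus give Weinstein structures and Weinstein homotopies. We return to integrable structures by the following theorem of Cieliebak and Eliashberg.

\begin{thm}[{\cite[Theorem~1.1 and Chapters~13, 15]{CE}}]\label{t:CE}
Every Weinstein structure on a compact domain is Weinstein homotopic to one induced by a Stein structure. Two Stein structures inducing homotopic Weinstein structures are Stein homotopic.
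\end{thm}

\begin{proof}[Proof of Theorem~\ref{t:general}]
We use two convexity properties. First, for a fixed $J$ the functions $\phi$ making $(J,\phi)$ almost Stein form a convex set, and each of them also works for all nearby $J$. When such a function exists for each member of a family of almost complex structures, a partition of unity therefore gives a family of them. Second, suppose that $(J,\phi)$ is almost Stein and that $J$ is adapted to a strong filling $(P,\om)$, with Liouville form $\la$ near $\del P$. Then the forms
\begin{equation}\label{e:segment}
(1-t)\om+t\,d\la_\phi,\qquad t\in[0,1],
\end{equation}
all tame $J$. They have convex boundary, because $(1-t)\la+t\la_\phi$ restricts to a positive contact form for $\xi$. If $\la$ is a global primitive, this is a Liouville homotopy.

(2) Let $\mathcal T$ be the space of triples $(\la,J,\phi)$, where $\la\in\mathcal L$, $J$ is adapted to $\la$ and $(J,\phi)\in\mathcal S$. By the second property, $(J,\phi)\mapsto(\la_\phi,J,\phi)$ embeds $\mathcal S$ in $\mathcal T$ as a deformation retract. An exact filling contains no holomorphic sphere. So by Proposition~\ref{p:adapted}(1) and the first property, the projection from $\mathcal T$ to the space of all adapted pairs $(\la,J)$ has a section and convex fibers. It is therefore a homotopy equivalence. Finally, forgetting $J$ is a weak homotopy equivalence onto $\mathcal L$.

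(1) The first map is surjective by (2) and Theorem~\ref{t:CE}. It remains to show that the composition is bijective.

Let $(P,\om)$ be a minimal strong filling and $J$ a generic adapted structure. Holomorphic spheres lie in the interior by the maximum principle. The simple ones have $c_1\ge1$, since their moduli space has dimension $2c_1-2$. By minimality and Proposition~\ref{p:adapted}(2) there are none. Proposition~\ref{p:adapted}(1), the path~\eqref{e:segment} and Theorem~\ref{t:CE} now deform $\om$ to a Stein form. This proves surjectivity.

Next, let $(J_0,\phi_0)$ and $(J_1,\phi_1)$ be Stein structures on $P$, and suppose that their symplectic forms are joined by a path $\om_t$ with convex boundary. By Gray's theorem each $(P,\om_t)$ fills $(Y,\xi)$. Join $J_0$ to $J_1$ by a generic path $J_t$ of structures adapted to $\om_t$. The endpoints need no perturbation, as they admit no spheres. The parametrized moduli spaces of simple spheres have dimension $2c_1-1$, so again every simple $J_t$--sphere has $c_1\ge1$. By Proposition~\ref{p:adapted}(2) it is embedded, of square $-1$. But a 4--manifold with a Stein structure contains no smoothly embedded sphere of square $-1$~\cite{LiMa}. So there are no $J_t$--spheres for any $t$.

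Proposition~\ref{p:adapted}(1) and the first convexity property give a path of almost Stein structures $(J_t,\phi_t)$ with the prescribed endpoints. By Theorem~\ref{t:CE}, $J_0$ and $J_1$ are Stein homotopic.
\end{proof}

\section{Fillings and affine surfaces}\label{s:fillings}

This section relates the fillings of $(Y,\xi_Y)$ to Looijenga pairs. By Theorem~\ref{t:general}, it is enough to do so through Liouville homotopies.

\subsection*{The complement of a divisor}
The following construction is a variant of those of Seidel~\cite{Se} and McLean~\cite{McL}. We give the details because our divisors need not have orthogonal crossings.

Let $D=\bigcup C_i$ be a symplectic divisor in a closed symplectic 4--manifold $(X,\om)$, that is, a union of embedded symplectic surfaces meeting transversely and positively, without triple points. Assume that
\begin{equation}\label{e:class}
[\om]=2\pi\sum z_i\PD[C_i],\qquad z_i>0 .
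\end{equation}
Choose a tame $J$ making the $C_i$ holomorphic. Choose Hermitian line bundles $E_i$ with unitary connections, and sections $s_i$ vanishing transversely and exactly on $C_i$, with $\nabla s_i$ complex linear at the points of $C_i$. On $X\setminus D$ write $\nabla s_i/s_i=d\log|s_i|+i\theta_i$. The form $d\theta_i$ extends over $X$ and represents $-2\pi\PD[C_i]$. So there is a smooth 1--form $\eta$ on $X$ such that
\begin{equation}\label{e:primitive}
\la=\eta-\sum z_i\theta_i
\end{equation}
is a primitive of $\om$ on $X\setminus D$. Put $\rho=-\sum z_i\log|s_i|$.

\begin{lemma}\label{l:complement}
For large $R$, $(\{\rho\le R\},\la)$ is a Liouville domain. Its Liouville deformation class does not depend on the choices, and does not change under an isotopy of $D$ through symplectic divisors.
\end{lemma}

\begin{proof}
The antilinear part of $\nabla s_i$ is $O(|s_i|)$. Hence $d\rho+i\la$ has bounded antilinear part, which means that $d\rho-\la\circ J$ is bounded. Since the $C_i$ meet transversely, $|d\rho|\to\infty$ as one approaches $D$. So the Liouville field $Z$ of $\la$ satisfies $|Z|\to\infty$, and
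\[
d\rho(Z)=\om(Z,JZ)+O(|Z|)>0
\]
near $D$. This proves the first assertion, uniformly in compact families.

It remains to join, along an isotopy of $D$, the choices made at its two ends. For $J$ the only issue is at a node. There $J=J_1\oplus J_2$ is a pair of complex structures on the two branches, that is, a point of a product of two hyperbolic planes. In unitary coordinates on the branches, the mixed term of $\om$ has a $(1,1)$--coefficient $b$ and a $(2,0)$--coefficient $c$. They can be normalized so that $J$ is tame exactly when $|b|<1$, and $\om^2/2$ is $1-|b|^2+|c|^2$ times the product of the area forms. So $\kappa=|b|^2-|c|^2$ is independent of $J$, and $\kappa<1$ because the node is positive. The squared norm $|b|^2+|c|^2$ is a geodesically convex function of $J$ with infimum $|\kappa|$. Hence the tame $J$ form a nonempty convex set.

The sections $s_i$ can be carried along a path of structures $J$ by real linear automorphisms of $E_i$. Two choices of $(E_i,s_i)$ for the same $J$ become isomorphic after a linear homotopy near $C_i$. Finally, the metrics, the connections and $\eta$ range over convex sets.
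\end{proof}

For an affine Looijenga pair with $\sum z_iC_i$ ample, take for $\om$ a K\"ahler form satisfying~\eqref{e:class}. Use the integrable $J$, the canonical sections of $\mathcal O(C_i)$ and the Chern connections. By the $\del\bar\del$--lemma the metrics can be chosen so that $\eta=0$. Then $\la=\la_\rho$, and $\{\rho\le R\}$ is the Stein domain $P(X,D)$.

A blowup of an affine pair at a node of $D$, with the reduced total transform of $D$, is again an affine pair. Such blowups, and changes of $z_i$ and $\om$, do not affect the Stein deformation class of $P(X,D)$. Indeed, on the blowup both functions $\rho$ have logarithmic poles with positive coefficients along every boundary component. Their convex combinations are thus $J$--convex and have no critical points outside a fixed compact set.

\subsection*{Affine models}
We use the following results of Li--Mak and Li--Mak--Min. The first assertion of (1) is part of~\cite[Theorem~1.3]{LMM}, and the second is the existence of K\"ahler representatives from~\cite{LM2,LM3}. Part (2) is the strict case of~\cite[Theorem~1.4]{LM2}.

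\begin{thm}\label{t:LM}
Let $D$ be a cycle of symplectic spheres in a closed symplectic 4--manifold $(X,\om)$. Suppose that $X\setminus D$ is minimal and that some combination of the classes $[C_i]$ has positive square.
\begin{enumerate}
\item The class $[D]$ is Poincar\'e dual to $c_1(X)$. Moreover, there are a Looijenga pair $(X',D')$ and a diffeomorphism $X\to X'$ taking each $[C_i]$ to $[C_i']$.
\item Let $(X',D',\om')$ be another triple satisfying the hypotheses, and suppose that a diffeomorphism $X\to X'$ takes each $[C_i]$ to $[C'_i]$ and $[\om]$ to $[\om']$. Then some symplectomorphism $X\to X'$ takes $D$ to a divisor isotopic to $D'$ through symplectic divisors.
\end{enumerate}
\end{thm}

\begin{prop}\label{p:affine}
Let $Y\in\F$. Every Stein filling $P$ of $(Y,\xi_Y)$ is Stein deformation equivalent to $P(X',D')$, where $(X',D')$ is an affine Looijenga pair and $D'$ has the same self-intersections as the cycle $D\subset W_Y$.
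\end{prop}

\begin{proof}
The cap $W_Y$ is built in~\cite{LM1} from the local models of Gay and Stipsicz~\cite{GS}. Its Liouville form is defined on all of $W_Y\setminus D$, and its Liouville flow carries $\del W_Y$ toward $D$. Near a smooth point of $C_i$, the Liouville form is the sum of a smooth form and $(\frac12r^2-z_i)\,d\vartheta$, where $z_i>0$ and $re^{i\vartheta}$ is a unitary normal coordinate. Near a node it is the sum of two such terms.

Rescale $P$ and glue it to $W_Y$ along a piece of the symplectization. We get a closed manifold $(X,\om)$ with a primitive of the form~\eqref{e:primitive} on $X\setminus D$. So~\eqref{e:class} holds, and $P$ is Liouville deformation equivalent to the domain of Lemma~\ref{l:complement}.

Since $X\setminus D$ is exact and $[\om]^2>0$, Theorem~\ref{t:LM}(1) gives a Looijenga pair $(X',D')$. After a deformation of this pair, no $(-2)$--curve is disjoint from $D'$~\cite[Proposition~4.1]{GHK}. The class $H'=\sum z_iC_i'$ has positive square, and it is positive on each $C_i'$ because $C_i$ has positive area. An irreducible curve disjoint from $D'$ would have negative square by the Hodge index theorem, and so would be a $(-2)$--curve by adjunction. Hence $H'$ is positive on every curve, and it is ample by the Nakai--Moishezon criterion.

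Give $X'$ a K\"ahler form in the class $2\pi\PD(H')$. Theorem~\ref{t:LM}(2) and Lemma~\ref{l:complement} show that $P$ and $P(X',D')$ are Liouville deformation equivalent. By Theorem~\ref{t:general} they are Stein deformation equivalent.
\end{proof}

The lattice argument in the next proof is familiar from the theory of anticanonical pairs; compare~\cite{Fr,GHK}.

\begin{prop}\label{p:isometry}
Let $(X,D)$ and $(X',D')$ be affine Looijenga pairs. Suppose that an isometry $g\colon H_2(X;\Z)\to H_2(X';\Z)$ maps the classes $[C_i]$ bijectively to the classes $[C_i']$. Then $P(X,D)$ and $P(X',D')$ are Liouville deformation equivalent.
\end{prop}

\begin{proof}
Let $H=\sum z_iC_i$ be ample, with $z_i>0$. Every curve in $X'$ meets $D'$, so $H'=g(H)$ is ample as well. By Theorem~\ref{t:LM}(2) and Lemma~\ref{l:complement}, it suffices to show that $g$ is induced by a diffeomorphism.

Note that $g(K_X)=K_{X'}$. Let $C\subset X$ be an irreducible curve not contained in $D$. Then $C\cdot D\ge1$, so $C\cdot C\ge-1$ by adjunction. The line bundle of class $g(C)$ therefore has Euler characteristic $1+\frac12(C\cdot C+C\cdot D)\ge1$. Its second cohomology vanishes, since $(K_{X'}-g(C))\cdot H'<0$. So $g(C)$ is effective. By symmetry, $g$ identifies the effective classes of $X$ with those of $X'$.

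The class of a $(-1)$--curve is not a sum of two nonzero effective classes. Its image under $g$ is thus represented by an irreducible curve, which is a $(-1)$--curve by adjunction. After contracting both curves, $g$ induces an isometry which again preserves canonical and effective classes. Repeating this, we reach minimal rational surfaces. These are diffeomorphic to $\CP$, $S^2\times S^2$ or $\CP\#\overline{\CP}$, and every isometry between their lattices is induced by a diffeomorphism. Lifting it through the blowups gives a diffeomorphism inducing $g$.
\end{proof}

\section{Identifying the Stein structures}\label{s:identify}

To prove Theorem~\ref{t:main} we must turn a homotopy equivalence of fillings into an isometry as in Proposition~\ref{p:isometry}. Its restriction to the boundary need not extend over the cap. It does extend after blowing up nodes.

\begin{lemma}\label{l:extend}
Let $Y\in\F$, let $N$ be the plumbed neighborhood of the cycle $D\subset W_Y$, and let $f\colon\del N\to\del N$ be an orientation-preserving homotopy equivalence. Then there are iterated blowups $N_1$, $N_2$ of $N$ at nodes and an orientation-preserving homeomorphism $N_1\to N_2$ which matches the oriented components of the two total transforms of $D$, and whose restriction to the boundary is homotopic to $f$.
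\end{lemma}

\begin{proof}
We use the toric description of $N$. Index the components of $D$ periodically by $\Z$, and define $v_i\in\Z^2$ by
\[
v_0=(1,0),\qquad v_1=(0,1),\qquad v_{i-1}+(C_i\cdot C_i)v_i+v_{i+1}=0 .
\]
If $D$ has $\ell$ components, then $v_{i+\ell}=Av_i$, where $A\in SL_2(\Z)$ is conjugate to the monodromy of $Y$ or to its inverse. View $\R$ as the universal cover of the circle of rays in $\R^2$. The rays of the $v_i$ lift to an increasing sequence $\Sigma_0\subset\R$ with steps less than $\pi$. Let $\tilde A\colon\R\to\R$ be the lift of $A$ which shifts this sequence by $\ell$ places. Since $A$ has trace less than $2$, it has no positive eigenvalue, and so $\tilde A$ has no fixed point. We have
\[
\del N=(T^2\times\R)/\big((x,\vartheta)\sim(Ax,\tilde A\vartheta)\big).
\]

A \textbf{fan} will be a nonempty, discrete, $\tilde A$--invariant set $\Sigma\subset\R$ of rational rays, in which consecutive rays are less than $\pi$ apart and are generated by a basis of $\Z^2$. Cut $\R$ invariantly into intervals, one around each ray of $\Sigma$. Form $N_\Sigma$ from $\del N\times[0,1]$ by the following identifications in $\del N\times\{1\}$: over the interval around the ray with primitive generator $v$, collapse the circles parallel to $v$, and over the endpoints collapse the whole tori. Then $N_\Sigma$ is a cyclic plumbing with one sphere for each $\tilde A$--orbit in $\Sigma$, and $v$ is the oriented meridian of its sphere. In particular $N_{\Sigma_0}=N$. Inserting the sum of two consecutive generators amounts to blowing up a node. Every fan containing $\Sigma_0$ arises by such insertions, and any two fans are contained in a third.

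Since $b_1(Y)=1$, the automorphism of $\pi_1(\del N)=\Z^2\rtimes_A\Z$ induced by $f$ preserves $\Z^2$. Let it act by $G\in GL_2(\Z)$ on $\Z^2$ and by $e=\pm1$ on the quotient. Then $GAG^{-1}=A^e$, and $e=\det G$ because $f$ preserves orientation. Let $\tilde G$ be a lift of $G$ to $\R$. The maps $\tilde G\tilde A\tilde G^{-1}$ and $\tilde A^e$ lift the same circle map and have the same translation number, so they are equal. Hence, for any map $c\colon\R\to T^2$ with $c\circ\tilde A=A^ec$, the formula
\begin{equation}\label{e:affine}
(x,\vartheta)\longmapsto(Gx+c(\vartheta),\tilde G\vartheta)
\end{equation}
defines a homeomorphism of $\del N$. On a fundamental domain, $c$ can be any loop based at $0$. So these homeomorphisms realize all automorphisms of $\pi_1(\del N)$ with the given $G$ and $e$. As $\del N$ is aspherical, $f$ is homotopic to one of them.

Choose a fan $\Sigma$ containing $\Sigma_0$ and $\tilde G^{-1}\Sigma_0$, and put $N_1=N_\Sigma$ and $N_2=N_{\tilde G\Sigma}$. The map~\eqref{e:affine} takes oriented circles parallel to $v$ to oriented circles parallel to $Gv$. Its product with the identity of $[0,1]$ therefore descends to the required homeomorphism.
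\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Part (1) is Proposition~\ref{p:affine}.

(2) Stein deformation equivalent domains are orientation-preserving diffeomorphic. Conversely, let $f\colon(P,\del P)\to(P',\del P')$ be an orientation-preserving homotopy equivalence. By Proposition~\ref{p:affine} we may assume that $P=P(X,D)$ and $P'=P(X',D')$, with $X=P\cup N$ and $X'=P'\cup N$. Apply Lemma~\ref{l:extend} to $f|_{\del P}$. The manifolds $X_1=P\cup N_1$ and $X_2=P'\cup N_2$ underlie affine pairs obtained from $(X,D)$ and $(X',D')$ by blowing up nodes.

After a homotopy in a collar, $f$ glues with the homeomorphism $N_1\to N_2$ to give a map $X_1\to X_2$ of degree one. By the Mayer--Vietoris sequence this map is a homology isomorphism. So it induces an isometry on $H_2$, which matches the components of the two cycles. Blowing up nodes does not change the Stein domains, so Proposition~\ref{p:isometry} shows that $P$ and $P'$ are Liouville deformation equivalent. By Theorem~\ref{t:general} they are Stein deformation equivalent.

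(3) By~\cite[Theorems~3.1, 3.2 and~3.5]{GL}, the Stein fillings of $(Y,\xi_Y)$ have finitely many oriented diffeomorphism types. They have only one if $Y$ is elliptic, or parabolic with $n<4$. By (2), the same holds for Stein deformation classes.

There remains the cycle $(0,4)$. In an affine pair with this cycle, $K_X^2=D\cdot D=8$. So $X$ is a Hirzebruch surface, $C_1$ is a fiber and $C_2=-K_X-C_1$. The lattice with these two classes is determined by its parity. Blowing up a node of $D$ and contracting the strict transform of $C_1$ changes the parity, and preserves both the sequence $(0,4)$ and the surface $X\setminus D$. Uniqueness now follows from Propositions~\ref{p:affine} and~\ref{p:isometry} and Theorem~\ref{t:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rigid}]
Let $P'$ be a Stein domain orientation-preserving homeomorphic to $P$. It fills a contact structure $\xi'$ on $Y$, and $b_1(P')=b_1(P)=0$ by~\cite[Theorem~1.1]{GL}. Both $\xi'$ and $\xi_Y$ are tight, and they have no Giroux torsion by~\cite{Ga}.

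By Christian's theorem~\cite[Theorem~1.1]{Ch}, virtually overtwisted structures on elliptic bundles are not strongly fillable. On hyperbolic bundles, each of their fillings is obtained by attaching a round 1--handle to a filling of a lens space. The cocore of this handle is a nonseparating solid torus, so such a filling has $b_1>0$. Hence $\xi'$ and $\xi_Y$ are both universally tight.

An elliptic bundle, or a hyperbolic bundle with negative trace, has only one universally tight structure without Giroux torsion, up to contactomorphism~\cite{Gi,Ho}. Its coorientation plays no role, since it is reversed by fiberwise multiplication by $-1$. Thus $P'$ fills $(Y,\xi_Y)$, and Theorem~\ref{t:main}(2) applies.
\end{proof}

\end{document}
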